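\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\def\p{\partial}
\def\eps{\varepsilon}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\sg{\mathsf g}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Infinite time pinch off in a Hele-Shaw model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the lubrication model of a thin neck in a Hele-Shaw cell,
\[
\p_th+\p_x(h\,\p_x^3h)=0,\qquad h(\pm1,t)=1,\quad \p_x^2h(\pm1,t)=P>2 .
\]
Constantin, Elgindi, Nguyen and Vicol showed that positive solutions pinch off in finite or infinite time. We prove that the second alternative occurs for every $P>2$, in the way predicted in 1993 by Constantin, Dupont, Goldstein, Kadanoff, Shelley and Zhou: a film $t^{-1}U(x)$ drains through two necks of width $t^{-2}$, and $t^4\min h$ has a positive limit. We also prove that the film is universal. Every global positive solution satisfies $th\to U$, with no assumption of symmetry or smallness. So does every weak solution obeying the energy inequality, unless its film dries out exactly.
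\end{abstract}

\maketitle

\section{Introduction}

A neck of viscous fluid in a Hele-Shaw cell becomes thinner when fluid is drawn from its ends. In \cite{CDGKSZ} this flow was reduced to the thin film equation with linear mobility, in order to find out whether the neck breaks. The equation is degenerate and of fourth order, and it has no comparison principle. Its theory rests on energy and entropy estimates \cite{BF,BBD,Bernis}.

Two kinds of breakup have been described by numerics and matched asymptotics. In the scenario of \cite{CDGKSZ}, developed further in \cite{BBDK}, breakup takes infinite time. A central film of thickness $t^{-1}$ is joined to two menisci by necks of width $t^{-2}$ and thickness $t^{-4}$. Other data appear to break in finite time \cite{DGKZ,ABB,KB,DDFBM}. For the mobility $h^n$, finite time rupture was proved in \cite{BBD} for $n<\frac12$, and recently in \cite{HJ} for $n<1$ on the torus. For the Hele-Shaw model itself, Constantin, Elgindi, Nguyen and Vicol \cite{CENV} proved that a solution stays regular while it is positive, and that above a critical pressure its infimum over its lifespan is zero. Their argument is by contradiction. It gives no rate, and it does not tell whether any solution stays positive for all time.

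In this paper we establish the scenario of \cite{CDGKSZ}. We construct global positive solutions with the predicted film and necks, and we show that the predicted film attracts all global positive solutions. Convergence to self-similarity was known for the mass preserving spreading of a droplet \cite{CT,CU}. For convergence to a steady state with a dry region, the closest results we know are the power law lower bounds of \cite{BCS}, for a different equation with a higher mobility exponent.

The problem is
\begin{gather}
\p_th+\p_x(h\,\p_x^3h)=0,\qquad x\in I=(-1,1),\label{eq}\\
h(\pm1,t)=1,\qquad \p_x^2h(\pm1,t)=P.\label{bc}
\end{gather}
We fix $P>2$ and set
\[
L=\sqrt{2/P},\qquad a=1-L,\qquad h_P(x)=\tfrac P2(|x|-a)_+^2,\qquad y=a-|x| .
\]
The flux $hh_{xxx}$ is the derivative of
\[
W[h]=hh_{xx}-\tfrac12h_x^2=2v^3v_{xx},\qquad v=\sqrt h .
\]
The steady state $h_P$ minimizes the energy $E(h)=\int_I(\frac12h_x^2+Ph)$, because
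\[
\cE(h):=E(h)-E(h_P)=\frac12\int_I|\p_x(h-h_P)|^2+PM(h),\qquad M(h)=\int_{-a}^ah .
\]

Two profiles, constructed in Section \ref{s:prof}, enter the results. The \emph{film profile} $U$ is the positive solution of
\begin{equation}\label{U}
(UU''')'=U\ \text{ in }(-a,a),\qquad U=W[U]=0\ \text{ at }\pm a .
\end{equation}
We put $J=\int_0^aU$. By scaling, $J/a^5$ is an absolute constant. The \emph{neck profile} $H$ is the positive solution of
\begin{equation}\label{H}
W[H]=\xi\ \text{ on }\mathbb R,\qquad H\sim\sqrt{8/3}\,|\xi|^{3/2}\ \text{ as }\xi\to-\infty,\qquad H''(+\infty)=1 .
\end{equation}
In particular $HH'''=1$.

\begin{theo}[\bf Pinch off at infinite time]\label{t:exist}
For every $P>2$ there are $T>0$ and a smooth, even, strictly positive solution of \eqref{eq}--\eqref{bc} on $\overline I\times[T,\infty)$ such that, uniformly in $x$ as $t\to\infty$,
\[
h(x,t)=\big(1+O(t^{-1/40})\big)\times
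\begin{cases}
t^{-1}U(x),& |x|\le a-t^{-1},\\[2pt]
P\ell^2H\big((|x|-x_*(t))/\ell\big),& a-t^{-1}\le|x|\le1 .
\end{cases}
\]
Here $\ell=JP^{-2}t^{-2}$ and $x_*(t)=a-4\ell\log t+O(\ell)$. In particular,
\[
\lim_{t\to\infty}t^4\min_Ih(\cdot,t)=J^2P^{-3}\min_{\mathbb R}H>0 .
\]
\end{theo}

The next two theorems concern arbitrary data, and cover solutions continued past a finite time pinch off. Let $D(h)=\int_{\{h>0\}}hh_{xxx}^2$.

\begin{defi}[\bf Dissipative solution]
A dissipative solution is a continuous function $h\ge0$ on $\overline I\times[0,\infty)$ which belongs to $L^\infty_tH^1\cap L^2_{t,\rm loc}H^2$, solves $h_t+W[h]_{xx}=0$ in distributions, and has two further properties. For a.e.\ $t$, $h(t)$ is in $H^3_{\rm loc}(\{h(t)>0\})$ and satisfies \eqref{bc}. For a.e.\ $t_1$ and all $t_2>t_1$,
\begin{equation}\label{energy}
E(h(t_2))+\int_{t_1}^{t_2}D(h(t))\,dt\le E(h(t_1)).
\end{equation}
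\end{defi}

Global positive solutions are dissipative. So are the global weak solutions of \cite[Theorem A.1]{CENV}, which exist for all nonnegative $H^1$ data that are $H^3$ near $\pm1$ and satisfy \eqref{bc}; see the appendix.

\begin{theo}[\bf Rates for all solutions]\label{t:rate}
For every dissipative solution there is $C$ such that, for all $t>0$,
\[
\cE(h(t))\le \frac Ct,\qquad \int_t^\infty\big(\min_Ih(\cdot,t')\big)^{1/2}dt'\le\frac Ct .
\]
\end{theo}

Both rates are attained in Theorem \ref{t:exist}.

\begin{theo}[\bf Universality of the film]\label{t:univ}
Every dissipative solution satisfies exactly one of the following alternatives.
\begin{enumerate}
\item[(i)] As $t\to\infty$, $\ th(\cdot,t)\to U$ in $L^1(-a,a)$ and $t\,\cE(h(t))\to2PJ$.
\item[(ii)] $t\,\cE(h(t))\to0$, and for each $a'<a$ there is $T$ such that $h=0$ on $[-a',a']\times[T,\infty)$.
\end{enumerate}
In particular, {\rm(i)} holds for every solution that does not pinch off in finite time.
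\end{theo}

\begin{rema}
Alternative (ii) cannot be omitted, as $h=h_P$ shows. We do not prove that the necks of Theorem \ref{t:exist} are stable, or that every global positive solution has necks of this form. We do not treat $P=2$.
\end{rema}

The main difficulty in Theorem \ref{t:exist} is the linearization at $H$. It is not self-adjoint, it acts on the fast time $t^5$, and it might have unstable or purely imaginary eigenvalues. We avoid locating them by solving the equation in a sector of complex times, as one does for an ordinary differential equation at an irregular singular point \cite{Wasow}. Theorem \ref{t:univ} rests on a Lyapunov functional for the draining film: the Boltzmann entropy of the film, normalized to unit mass, relative to $U/2J$. Its monotonicity comes from a Nash inequality whose constant is just small enough.

Throughout, $c$ and $C$ are positive constants that may change from line to line.

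\section{Two stationary problems}\label{s:prof}

The profiles are not new. See \cite{BBKE} for existence and uniqueness of the draining profile, and \cite{CDGKSZ,BBDK} for the neck. We include short constructions which give the estimates we need.

\begin{prop}[\bf The film]\label{p:U}
Problem \eqref{U} has a unique positive solution. It is even, its flux is $F:=UU'''=\int_0^xU$, and
\begin{equation}\label{Uas}
U=Ay^{3/2}\big(1+O(y^{1/4})\big)\quad\text{as }y\to0,\qquad A=\sqrt{8J/3}.
\end{equation}
This expansion may be differentiated any number of times.
\end{prop}

\begin{proof}
With $U=v^2$ and $\omega=-W[U]$, the problem reads
\[
-v''=\frac{\omega}{2v^3},\qquad-\omega''=v^2,\qquad v(\pm a)=\omega(\pm a)=0 .
\]
The continuous functions $\omega$ comparable to $a^2-x^2$ form a complete space for the metric $\sup|\log(\omega_1/\omega_2)|$. For such $\omega$, small and large multiples of $(a^2-x^2)^{3/4}$ are sub- and supersolutions of the first equation. That equation obeys the comparison principle, so it has a unique solution $v$. The second equation then gives a new $\omega$ in the same space. This map preserves order and is homogeneous of degree $\frac12$, so it is a contraction. Existence, uniqueness and evenness follow.

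Next, $Jy(1-Cy^{5/2})\le\omega\le Jy$. Hence, for large $K$, the functions $\sqrt A\,y^{3/4}\pm Ky$ are a supersolution and (where positive) a subsolution on $(0,a)$. This gives \eqref{Uas}. The derivatives are estimated by interpolation and the equations.
\end{proof}

\begin{prop}[\bf The neck]\label{p:H}
Problem \eqref{H} has a unique positive solution. For some $\theta_0>0$ it extends holomorphically and without zeros to $|\im\xi|<\theta_0(1+|\re\xi|)$. In this region, for a real constant $c_1$,
\begin{align}
H&=\sqrt{8/3}\,(-\xi)^{3/2}\big(1+O(|\xi|^{-3/4})\big),&&\re\xi\to-\infty,\label{Hl}\\
H&=\tfrac12\xi^2-2\xi\log\xi+c_1\xi+O(\log^2|\xi|),&&\re\xi\to+\infty.\label{Hr}
\end{align}
\end{prop}

\begin{proof}
The equation for $v=\sqrt H$ is $v''=\xi/(2v^3)$. On $\xi<0$, the function $v_0=(8/3)^{1/4}|\xi|^{3/4}$ is a solution and $v_0+1$ is a supersolution. So there is a solution between them with $v(0)=1$. It is the only sublinear solution with this value, because the difference of two solutions is convex where it is positive.

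On $\xi>0$ the solution is convex. It cannot reach zero, since $v''$ would not be integrable there, so it is global. From $H'''=1/H$ and $H''(-\infty)=0$ we see that $H''$ is positive and increasing. Thus $H\ge c\xi^2$ for large $\xi$, and $H''(+\infty)$ is finite. The symmetry $H\mapsto\kappa^{-3}H(\kappa^2\xi)$ normalizes this limit to $1$ in exactly one way.

For large real $\xi_0$, rescale $H$ at $\xi_0$ by $|\xi_0|^{-3/2}H(|\xi_0|\,\cdot)$ on the left and by $\xi_0^{-2}H(\xi_0\,\cdot)$ on the right. Cauchy's existence theorem extends these functions to complex discs of fixed radius, where they equal $v_0^2+O(|\xi_0|^{-3/4})$ and $\frac12\xi^2+o(1)$ respectively. This gives the extension and \eqref{Hl}. Integrating $H'''=1/H$ gives first $H=\frac12\xi^2+O(|\xi|\log|\xi|)$, and then \eqref{Hr}.
\end{proof}

For any smooth positive $U$, with $F=UU'''$, expanding both sides shows that
\begin{equation}\label{alg}
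Uf'(Uf)'''=\big(U^2f'f''+\tfrac76UU'f'^2\big)'-q(f)+Fff',
\end{equation}
where
\[
q(f)=\big|Uf''+\tfrac23U'f'\big|^2+N|f'|^2,\qquad N=\tfrac{13}{18}U'^2-\tfrac{11}6UU'' .
\]
For the film profile we write
\[
\av f=\frac1{2J}\int_{-a}^afU,\qquad \Var f=\av{|f|^2}-|\av f|^2,\qquad Q(f)=\frac1{2J}\int_{-a}^aN|f'|^2 .
\]

\begin{prop}[\bf A Nash inequality]\label{p:nash}
We have $N\ge cy$. Every nonnegative $r\in H^1_{\rm loc}(-a,a)$ with $\av r<\infty$ satisfies
\begin{equation}\label{nash}
\av{r^2}\Var r\le\tfrac{63}{32}\,\av r^2\,Q(r).
\end{equation}
\end{prop}

What matters is that $\frac{63}{32}<2$. Taking $r=1+\eps f$, we also obtain $\Var f\le2Q(f)$ for bounded $f$.

\begin{proof}
{\bf Step 1.} (The function $Y=U^{2/3}$ is concave.) Since $v$ is concave, $p=-Y'\ge0$ on $[0,a]$. We have
\[
F=\tfrac38p^3+\tfrac94Ypp'-\tfrac32Y^2p'',\qquad p(0)=0,\qquad \tfrac38p(a)^3=F(a).
\]
If $p$ is not nondecreasing, choose $x_1<x_2$ maximizing $p(x_1)-p(x_2)>0$. Then $x_1$ is an interior local maximum, and $x_2$ is a local minimum or equals $a$. So $F(x_1)\ge\frac38p(x_1)^3>\frac38p(x_2)^3\ge F(x_2)$, which is false. Hence $3UU''\le U'^2$. With $\omega=\frac12U'^2-UU''$,
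\[
N=\tfrac23\omega+\tfrac7{18}(U'^2-3UU'')=\tfrac{13}9\omega-\tfrac7{18}UU'' .
\]
Thus $N\ge\frac23\omega\ge cy$ everywhere, and $N\ge\frac{13}9\omega$ where $U''\le0$.

{\bf Step 2.} (A lower bound for $N$.) Let $0\le x<a$ and $n(x)=\int_x^aU$. We claim that
\begin{equation}\label{NU}
NU\ge\tfrac87Jn .
\end{equation}
The function $U'''=F/U$ is nonnegative and increasing. So $U'/x$ increases, and $U$ is a convex function of $x^2$. Comparison with a chord gives
\[
n\le Uy\,\frac{2a+x}{3(a+x)}\le\frac23Uy .
\]
Therefore $n/y^{3/2}$ increases with $y$. It follows that $n\le J(y/a)^{3/2}$ and
\[
\omega=Jy-\int_x^an\ge Jy\big(1-\tfrac25(y/a)^{3/2}\big).
\]
Where $U''\le0$ we obtain $NU/(Jn)\ge\frac{13}9\cdot\frac35\cdot\frac32>\frac87$.

Since $U''$ is convex with mean zero on $(0,a)$, we have $U''(a/2)\le0$. So where $U''>0$ we have $y\le a/2$, and also $n\le\frac12Uy$ by convexity of $U$ on $(x,a)$. As $1-\frac25\,2^{-3/2}>\frac67$, there $NU/(Jn)\ge\frac23\cdot\frac67\cdot2=\frac87$.

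{\bf Step 3.} (The mass variable.) Let $\nu=\frac12+F/(2J)\in(0,1)$. Then $\av f=\int f\,d\nu$, and \eqref{NU} gives
\[
\mathcal I(r):=\int_0^1\min(\nu,1-\nu)\,r_\nu^2\,d\nu\le\tfrac74Q(r).
\]
By truncation and scaling we may take $r$ bounded with $\av r=1$. It remains to prove $V(1+V)\le\frac98\mathcal I(r)$, where $V=\Var r$.

The function $\operatorname{dist}(\nu,\mathbb Z)^{1/2}$ is even and subadditive. So, among subsets of $(0,1)$ of given measure, the interval starting at $0$ has the least perimeter for this weight. By the P\'olya--Szeg\H o principle we may assume that $r$ is monotone.

Let $f\ge0$ be bounded on $(0,\frac12)$ with $f(\frac12)=0$, and put $k=\int_0^\nu f$. Then $(\sqrt{\nu k})'\ge\sqrt f$. As in the transport proofs of such inequalities \cite{CNV},
\[
\int f^2\le\int f^{3/2}(\sqrt{\nu k})'\le\frac32\int\sqrt{\nu kf}\,|f'|\le\frac3{2\sqrt2}\Big(\int f\Big)\Big(\int\nu f'^2\Big)^{1/2}.
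\]
Let $\lambda\in[0,2]$ be the value of $r$ at $\nu=\frac12$, and $\delta=(1-\lambda)^2\le1$. Apply the last inequality to $(r-\lambda)_\pm$, each on its half of the interval, and call their integrals $k_\pm$. By Cauchy--Schwarz,
\[
(V+\delta)^2\le\tfrac98(k_+^2+k_-^2)\,\mathcal I(r),\qquad k_+^2+k_-^2\le\tfrac12(V+\delta).
\]
Also $k_-\le\lambda/2$ and $k_+=1-\lambda+k_-\le1-\lambda/2$, so $k_+^2+k_-^2\le\frac12(1+\delta)$. Hence
\[
\tfrac98\mathcal I(r)\ge2V\max\Big(1,\frac{V+\delta}{1+\delta}\Big)\ge V(1+V).\qedhere
\]
\end{proof}

\section{A linear problem}\label{s:lin}

\subsection{An approximate solution}
We seek an even solution and work on $[0,1]$. Let $t=e^s$, where $s$ is complex, $\re s$ is large and $|\im s|$ is small. All the coefficients below are holomorphic in $s$. Their bounds therefore extend to their $s$-derivatives, denoted by dots, in a narrower half-strip. Put
\[
\ell=JP^{-2}t^{-2},\qquad b=\ell\big(1+c_1-2\log(L/\ell)\big),\qquad \Lambda=\sqrt J\,\ell^{-5/2}.
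\]
Fix $\chi\in C_c^\infty((0,1);[0,1])$ equal to $1$ near $a$. We use a real coordinate $\zeta\in[0,1]$ that follows the neck:
\[
x=\zeta+b\chi(\zeta),\qquad \p_x=(1+b\chi')^{-1}\p_\zeta,\qquad z=\zeta-a .
\]
The equation for $\mathsf m=t\int_0^xh$ is
\begin{equation}\label{meq}
\p_s\mathsf m-\mathsf m-\dot b\chi\,\p_x\mathsf m+\p_x\mathsf m\,\p_x^4\mathsf m=0 .
\end{equation}

Let $g_0=(1+2\ell/L)\,tP\ell^2H((x-a-b)/\ell)$, so that $g_0\p_x^3g_0=J(1+2\ell/L)^2$. By \eqref{Hr} and the choice of $b$, the function $g_0/t$ satisfies both conditions \eqref{bc} at $x=1$ up to $O(|\ell\log\ell|^2)$. Our approximation to $th$ is
\[
g=g_0+\vartheta\,(U(\zeta)-g_0)+g_1,\qquad \vartheta=e^{\chi/(tz)}\mathbf 1_{z<0}.
\]
Here $g_1$ is a combination of two fixed real functions supported near $1$, with coefficients $O(|t||\ell\log\ell|^2)$, chosen so that $g/t$ satisfies \eqref{bc} exactly. Near $\zeta=0$ we have $g=U$. Set $V=\p_x^3g$ and $\bar m=\int_0^\zeta g\,(1+b\chi')\,d\zeta$.

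With $\eta=\frac1{40}$, $l=|\ell|$ and $d=l+|z|$, define the weights
\[
(\sg,\rho)=\big(d^{3/2},\,d^{-2\eta}\big)\ \text{ for }z\le0,\qquad
(\sg,\rho)=\big(l^{-1/2}d^2,\,(ld)^{-\eta}\big)\ \text{ for }z\ge0 .
\]
For $z\le-l$, \eqref{Uas} and \eqref{Hl} give $U/g_0=1+O(|z|^{1/4}+|l/z|^{3/4})$. Also $\vartheta=O(|tz|^k)$ for every $k$, and $1-\vartheta=O(|tz|^{-1})$ for $z<0$. Consequently
\begin{equation}\label{gapp}
g=U\big(1+O(|t|^{-1/4})\big)\ \text{ for }z\le-|t|^{-1},\qquad
g=g_0\big(1+O(|t|^{-1/4})\big)\ \text{ for }z\ge-|t|^{-1},
\end{equation}
and the errors keep their size under $d^k\p_\zeta^k$. Using $g=g_0+g_1$ and \eqref{Hr} for $z\ge0$, we find
\begin{gather*}
c\,\sg\le|g|\le C\sg,\qquad gV=F(\min(\zeta,a))+O(|t|^{-1/4}),\\
\bar m=F(\min(\zeta,a))+t\int_0^\zeta h_P+O(|t|^{-1/4}).
\end{gather*}
Since $\dot bg=O(|t|^{-1}\log|t|)$, the residual of $\bar m$ in \eqref{meq} satisfies
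\begin{equation}\label{res}
\sup_\zeta|\mathrm{Res}|\le C|t|^{-1/4}.
\end{equation}

Let $Y=C[0,1]$ and $X=\{m\in C^4[0,1]:m(0)=m''(0)=m'(1)=m'''(1)=0\}$, with the norms
\[
\|G\|_{Y_s}=\sup\frac{|G|}\rho,\qquad \|m\|_{X_s}=\sum_{k=1}^4\sup\frac{\sg\,d^{k-4}|m^{(k)}|}\rho .
\]
The norms at $s$ and $s'$ agree up to a factor $e^{C|s-s'|}$, and $\|G\|_{Y_s}$ decreases as $\re s$ increases. If $\|m\|_{X_s}\le1$, then
\begin{equation}\label{emb}
|m|\le C,\qquad |m'|\le\rho\,\sg\le C|t|^{1/10}\sg .
\end{equation}
In particular the operators
\[
\cA(s)=g\,\p_\zeta^4+V\p_\zeta-\tfrac98
\]
are uniformly bounded from $X_s$ to $Y_s$.

The fast time is $\tau=\Lambda/5$, so that $\p_s=\Lambda\p_\tau$. For real $s_0$ and small $\eps>0$, let $S$ be the image of the closed sector $|\arg(\tau-\tau(s_0))|\le\eps$ in the $s$-plane. It is convex, and on it $|\arg(s-s_0)|\le\eps$ and $|\im s|\le\eps/5$. Let $\mathscr Y$ be the space of functions $G:S\to Y$, holomorphic in the interior, with finite norm
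\[
\sup_s\|G(s)\|_{Y_s}+\sup_{0<|s-s'|\le1}|s-s'|^{-1/2}\|G(s)-G(s')\|_{Y_s}.
\]
Define $\mathscr X$ in the same way.

\begin{theo}[\bf A right inverse]\label{t:lin}
There are $\eps,C>0$ such that, for all large $s_0$, the operator $\p_s+\cA$ has a linear right inverse $\mathcal T:\mathscr Y\to\mathscr X$ of norm at most $C$. It preserves the property of being real for real $s$.
\end{theo}

\subsection{The limit equations}
At the various scales, the equation $(\lambda+\cA)m=0$ reduces to systems of the form
\begin{equation}\label{lim}
\hat g\,w'''+\hat g'''w=j,\qquad j'=-\mu w,
\end{equation}
where $w$ stands for $m'$. A bound on $w$ by a power of the variable will always include the corresponding bounds on three derivatives. We use two instances of the persistence of exponential dichotomies for asymptotically constant linear systems \cite{Coppel}.

First, if $\hat g\sim cy^{3/2}$, then $\hat gw'''+\hat g'''w=0$ is asymptotically an Euler equation. Its exponents solve $\gamma(\gamma-1)(\gamma-2)=\frac38$, so they are
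\begin{equation}\label{roots}
\tfrac{5-\sqrt{13}}4,\qquad\tfrac12,\qquad\tfrac{5+\sqrt{13}}4 .
\end{equation}
None of them lies in $(\frac12,2]$.

Second, let $\mu\notin(-\infty,0]$, and let $\hat g$ be $H$, $|\xi|^{3/2}$ or $\xi^2$. Use the variable $\sigma=\int\hat g^{-1/4}d\xi$ and the unknowns $\hat g^{k/4}j^{(k)}$, $0\le k\le3$. At infinity \eqref{lim} tends to a constant system whose eigenvalues are the fourth roots of $-\mu$. So polynomially bounded solutions decay like $e^{-c|\sigma|}$, and at each infinite end they form a plane depending holomorphically on $\mu$.

We call $\mu\notin(-\infty,0]$ a \emph{neck eigenvalue} if \eqref{lim} with $\hat g=H$ has a nonzero polynomially bounded solution on $\mathbb R$. Multiplying $\mu j+Hj''''+j'/H=0$ by $\bar j/H$ gives $\re\mu\le\sup|H'|/H^2$. Neck eigenvalues are thus locally the zeros of a holomorphic Wronskian that is not identically zero. They form a discrete subset of $\mathbb C\setminus(-\infty,0]$.

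\begin{lemm}\label{l:liou}
In each of the following cases $w=0$.
\begin{enumerate}
\item[(a)] $w=m'=O(y^{3/2-2\eta})$, where $(\lambda-\frac98)m+Um''''+U'''m'=0$ on $[0,a)$, $m(0)=m''(0)=0$ and $\re\lambda\ge0$.
\item[(b)] \eqref{lim} holds on $\xi<0$ with $\hat g=A|\xi|^{3/2}$ and $\re\mu\ge0$, and $w=O(|\xi|^{3/2-2\eta})$.
\item[(c)] \eqref{lim} holds on $\mathbb R$ with $\hat g=H$ and $\mu=0$, and $w$ is $O(|\xi|^{3/2-2\eta})$ at $-\infty$ and $O(\xi^{1-\eta})$ at $+\infty$.
\item[(d)] \eqref{lim} holds with $\hat g=\xi^2$ and $\re\mu\ge0$, either on $(0,\infty)$ or on $(0,\xi_1]$ with $w(\xi_1)=w''(\xi_1)=0$. Moreover $w=O(\xi^{1-\eta})$ and $j(0+)=0$.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) Put $\kappa=\lambda-\frac18$, $w=Uf$, $j=Uw'''+U'''w=(1-\kappa)m$, and $f_0=j(a)/(2J)$. Then $\tilde w=w-f_0U$ solves $U\tilde w'''+U'''\tilde w=j-2Ff_0=O(y^2)$. By \eqref{roots}, $\tilde w=O(y^2)$, so $f=f_0+O(y^{1/2})$. Integration by parts and \eqref{alg} give
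\begin{equation}\label{linid}
\re\int j'\bar f=J|f_0|^2+\int q(f)+\int F'|f|^2 .
\end{equation}
Extend $f$ evenly. We have $j'=(1-\kappa)Uf$, $F'=U$ and $2f_0=(1-\kappa)\av f$. So \eqref{linid} implies
\[
(\re\kappa)\Var f+Q(f)+\tfrac14|1+\kappa|^2|\av f|^2\le0 .
\]
Since $\re\kappa\ge-\frac18$ and $\Var f\le2Q(f)$, we get $f=0$.

(b) If $\mu\ne0$, the solution decays exponentially at $-\infty$, and \eqref{linid} holds with $U$ replaced by $\hat g$. Now $F'=0$ and $N=\frac14A^2|\xi|$, and the left side is $-\re\mu\int\hat g|f|^2\le0$. Hence $f=0$. If $\mu=0$, then $j$ is constant and $O(|\xi|^{-2\eta})$, so $j=0$. Then $w$ is a combination of the powers \eqref{roots}, and its bound forces $w=0$.

(c) Again $j=0$. By \eqref{roots}, the solutions with the allowed growth at $-\infty$ form a plane. It is spanned by $H'$ and $3H-2\xi H'$. At $+\infty$ these behave like $\xi$ and $-\frac12\xi^2$, so $w=0$.

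(d) If $\mu=0$, then $j=0$ and $w$ is a quadratic polynomial. The bound and the boundary conditions force $w=0$. If $\mu\ne0$, then $\mu j+\xi^2j''''=0$ and $j=O(\xi^{2-\eta})$. Multiplying by $\bar j/\xi^2$ gives $\mu\int|j|^2/\xi^2+\int|j''|^2=0$, so $j=0$.
\end{proof}

\subsection{The resolvent}

\begin{prop}\label{p:res}
There are $\theta,c_0,C_0>0$ with the following property. For $|\im s|\le\theta$ and large $\re s$, the inverse $R(\lambda,s)=(\lambda+\cA(s))^{-1}$ exists and
\begin{equation}\label{resolv}
\|RG\|_{X_s}+|\lambda|\,\|RG\|_{Y_s}\le C\|G\|_{Y_s}
\end{equation}
in each of these cases:
\begin{enumerate}
\item[(i)] $\re\lambda\ge-\theta(1+|\lambda|)$ and $|\lambda/\Lambda|\notin(c_0,C_0)$;
\item[(ii)] $\lambda/\Lambda\in K$, where $K$ is a compact subset of $\{c_0\le|\mu|\le C_0,\ |\arg\mu|\le\frac{3\pi}4\}$ containing no neck eigenvalue.
\end{enumerate}
In case {\rm(ii)}, $C$ and the lower bound on $\re s$ depend on $K$.
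\end{prop}

\begin{proof}
The operator $\lambda+\cA:X\to Y$ is a compact perturbation of the isomorphism $g\p_\zeta^4$, so the a priori estimate suffices. In (i) we may take $s$ real and $\re\lambda\ge0$. Indeed, $\|\cA(s)-\cA(\re s)\|\le C|\im s|$, so the rest follows by perturbation after adjusting $c_0$ and $C_0$. We prove (i) first, and then decrease $\theta$ for (ii).

If the estimate fails, there are $s_n,\lambda_n,m_n$ with $\re s_n\to\infty$ and $\|(\lambda_n+\cA)m_n\|_{Y_{s_n}}\to0$, such that
\begin{equation}\label{loc}
\rho^{-1}\Big(|\lambda_nm_n|+\sum_{k=1}^4\sg\,d^{k-4}|m_n^{(k)}|\Big)
\end{equation}
has maximum $1$, attained at $\zeta_n=a+z_n$. In case (i) we may assume that $|\lambda_n/\Lambda_n|$ tends to $0$ or to $\infty$. Let $d_n,\sg_n,\rho_n$ be the weights at $\zeta_n$, and $\beta_n=|\lambda_n|d_n^4/\sg_n$. We pass to subsequences freely. In each rescaling below, the equation gives locally uniform convergence of the highest derivative. The limit is therefore nonzero.

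\underline{Case 1:} $\beta_n\to\infty$. Consider $|\lambda_n|m_n/\rho_n$ in the variable $\beta_n^{1/4}(\zeta-\zeta_n)/d_n$. These functions and their fourth derivatives are locally bounded, and the lower order terms of $\cA$ vanish in the limit. We obtain a bounded solution of $m''''+\mu m=0$ with $\mu\notin(-\infty,0]$, because $|\arg g|\le C|\im s|$. It is defined on $\mathbb R$, after an odd or even reflection if necessary. So it is zero, a contradiction.

\underline{Case 2:} $\beta_n$ is bounded. If $z_n\le-c$, then $\lambda_n$ is bounded, we are in case (i), and the limit contradicts Lemma \ref{l:liou}(a). Otherwise $\rho_n\to\infty$, and the term $\frac98m_n$ is negligible by \eqref{emb}. In the variable $z/d_n$, the functions
\[
w_n=\frac{\sg_nm_n'}{\rho_nd_n^3},\qquad j_n=-\frac{\lambda_nm_n}{\rho_n}
\]
converge to a solution of \eqref{lim} with $w\neq0$. Up to scaling, $\hat g$ is $A|\xi|^{3/2}$, $H$ or $\xi^2$, according as $z_n/l_n$ tends to $-\infty$, stays bounded, or tends to $+\infty$.

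In case (i), the first two possibilities contradict Lemma \ref{l:liou}(b) and (c). The third contradicts (d) once we check that $j(0+)=0$. Here $|\lambda_n|\le Cl_n^{-1/2}d_n^{-2}$, so $y_n=a(1+|\lambda_n|)^{-2/5}\gg l_n$. We integrate $m_n'$ from $a-y_n$ to $a$ and use \eqref{loc}:
\[
|\lambda_nm_n(a)|\le Cy_n^{-2\eta}+C|\lambda_n|y_n^{5/2-2\eta}\le C(1+|\lambda_n|)^{4\eta/5}\le C\rho_n(l_n/d_n)^{3\eta/5}.
\]
Thus $j_n(0)\to0$. Since $j_n'$ is uniformly bounded for $0\le z\le z_n$, we get $j(0+)=0$.

In case (ii), $|\lambda_n|$ is comparable to $l_n^{-5/2}$, so $z_n/l_n$ is bounded. In the variable $\xi=z/\ell$, the limit solves \eqref{lim} with $\hat g=H$ and $\mu\in K$ on a line $e^{i\phi}\mathbb R$, $|\phi|\le2\theta$. It decays there like $e^{-c|\sigma|}$. Continue it analytically to $\mathbb R$ along circular arcs. By Gr\"onwall's lemma it grows by at most $e^{C\theta|\sigma|}$, where $c$ and $C$ depend only on $c_0$ and $C_0$. For small $\theta$ it still decays, so $\mu$ is a neck eigenvalue. This is a contradiction.
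\end{proof}

\begin{lemm}\label{l:slow}
As $\re s\to\infty$, the derivatives $\p_sR$ and $\p_s^2R$ tend to zero in the operator norm of $Y_s$. The convergence is locally uniform in $(\lambda,\im s)$ for $\re\lambda>-\theta(1+|\lambda|)$ and $|\im s|<\theta$.
\end{lemm}

\begin{proof}
These are locally bounded holomorphic families. By Vitali's theorem, applied to matrix elements of their translates in $s$, it suffices to treat $\p_sR=-R\dot\cA R$ for $\lambda>0$ and real $s_n\to\infty$.

Let $\|G_n\|_{Y_{s_n}}\le1$. Then $\dot\cA RG_n$ is bounded in $Y_{s_n}$, and by \eqref{gapp} it tends to zero locally uniformly on $[0,a)$. So $m_n=R\dot\cA RG_n$ is bounded in $X_{s_n}$, and by Lemma \ref{l:liou}(a) it tends to zero locally uniformly on $[0,a)$. On $[a-\delta,1]$ we have $|m_n|/\rho\le C\delta^{2\eta}+o(1)$ by \eqref{emb}. Hence $\|m_n\|_{Y_{s_n}}\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:lin}}
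We adapt the contour formula of Da Prato and Grisvard \cite{DG}. We may assume that no neck eigenvalue has modulus $c_0$ or $C_0$. Choose $\eps<\min(\theta,1)/10$ so that the annulus $c_0\le|\mu|\le C_0$ contains no neck eigenvalue with $\frac\pi2<|\arg\mu|\le\frac\pi2+5\eps$. The annulus contains finitely many with $\re\mu\ge0$. Let $\gamma$ consist of small, equal, positively oriented circles around them, lying in the annulus and in $|\arg\mu|\le\frac\pi2+\frac\eps2$. Let
\[
\Gamma=-\eps+e^{\pm i(\pi/2+3\eps)}[0,\infty),
\]
oriented upwards. For $|\im s|\le3\eps/10$, estimate \eqref{resolv} holds on the closed region to the right of $\Gamma$ and outside $\Lambda\gamma$. Write $\oint$ for $\frac1{2\pi i}\int_{\Gamma\cup\Lambda\gamma}$. By Cauchy's theorem, $\oint R\,d\lambda/\lambda=-R(0,s)$.

Let $\|G\|_{\mathscr Y}\le1$. Define
\[
B_\lambda(s)=\begin{cases}
\displaystyle-e^{\lambda(s-s_0)}G(s_0)+\lambda\int_{s_0}^se^{\lambda(s-s')}G(s')\,ds',&\lambda\in\Gamma,\\[8pt]
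\displaystyle-\mu\int_\tau^\infty e^{\mu(\tau-\tau')}G(s(\tau'))\,d\tau',&\lambda=\Lambda(s)\mu,\ \mu\in\gamma.
\end{cases}
\]
The first integral is along a segment, on which $\re(\lambda(s-s'))\le-c|\lambda||s-s'|$. The second is along $\tau+e^{\pm i\eps}[0,\infty)$, with the sign chosen so that $\re(\mu e^{\pm i\eps})>0$ on the circle in question. This is where complex time is used: the kernel decays even around a purely imaginary eigenvalue.

On $\Lambda\gamma$, derivatives in $s$ are taken at fixed $\mu$. On both contours,
\begin{equation}\label{B}
\dot B_\lambda=\lambda(B_\lambda+G),\qquad\|B_\lambda+G\|_{Y_s}\le C|\lambda|^{-1/2}.
\end{equation}
For the bound, note that $B_\lambda=-G$ when $G$ is constant. So we may subtract $G(s)$ from $G$ and use its H\"older continuity. It follows from \eqref{B} that $\|B_\lambda\|_{\mathscr Y}\le C$. Set
\[
\mathcal T_0G=\oint RB_\lambda\frac{d\lambda}\lambda=R(0,s)G+\oint R\,(B_\lambda+G)\frac{d\lambda}\lambda .
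\]

{\bf Step 1.} ($\mathcal T_0:\mathscr Y\to\mathscr X$ is bounded.) The last integral converges in $X_s$ and is bounded there. Only the H\"older bound for its part over $\Gamma$ needs proof. Let $\delta=|s-s'|\le1$. The variation of $R$ contributes $O(\delta)$, and the range $|\lambda|>1/\delta$ contributes $O(\delta^{1/2})$. For $|\lambda|\le1/\delta$, the increment of $B_\lambda$ is $O(\delta|\lambda|^{1/2})$, which contributes $O(\delta^{1/2})$. What remains is
\[
\Big(\int_{\Gamma\cap\{|\lambda|\le1/\delta\}}R\,\frac{d\lambda}\lambda\Big)\big(G(s)-G(s')\big).
\]
The operator in brackets is uniformly bounded from $Y_s$ to $X_s$. Indeed, the portion $c_0\le|\lambda/\Lambda|\le C_0$ has bounded length for $|d\lambda/\lambda|$. The other portions can be deformed to the right into circular arcs, at the cost of the residue at $0$.

{\bf Step 2.} ($\mathcal T_0$ is nearly a right inverse.) The function $B_\lambda+G$ is holomorphic in $\lambda$ to the left of $\Gamma$ and inside $\Lambda\gamma$, and it obeys \eqref{B} there. So $\oint(B_\lambda+G)\,d\lambda/\lambda=0$. Since $\cA R=1-\lambda R$,
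\[
\cA\mathcal T_0G=G-\oint R(B_\lambda+G)\,d\lambda,\qquad
\p_s\mathcal T_0G=\oint R(B_\lambda+G)\,d\lambda+\oint\dot RB_\lambda\frac{d\lambda}\lambda ,
\]
where the integrals converge in $Y_s$. Thus $(\p_s+\cA)\mathcal T_0=1+\mathcal K$, with $\mathcal KG$ the last integral.

By Cauchy's estimates, $\dot R$ and $\ddot R$ are $O(1/|\lambda|)$ on $Y_s$. So $\Lambda\gamma$ contributes $O(1/\Lambda(s_0))$ to the norm of $\mathcal K$ on $\mathscr Y$. The contribution of $\Gamma$ tends to zero as $s_0\to\infty$, by Lemma \ref{l:slow} and dominated convergence. We take $\mathcal T=\mathcal T_0(1+\mathcal K)^{-1}$. The whole construction commutes with $G(s)\mapsto\overline{G(\bar s)}$. \qed

\section{Proof of Theorem \ref{t:exist}}

Substitute $\mathsf m=\bar m+t^{-1/8}m$ in \eqref{meq}. We obtain $(\p_s+\cA)m=\mathcal N(m)$, where
\[
\mathcal N(m)=-t^{1/8}\mathrm{Res}-\big[g(\p_x^4-\p_\zeta^4)+V(\p_x-\p_\zeta)-\dot b\chi\p_x\big]m-t^{-1/8}\p_xm\,\p_x^4m .
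\]
The operator in brackets has norm $O(|b|+|\dot b|)$ from $X_s$ to $Y_s$. Let $t_0=e^{s_0}$. By \eqref{res} and \eqref{emb},
\[
\|\mathcal N(0)\|_{\mathscr Y}\le Ct_0^{-1/8},\qquad
\|\mathcal N(m)-\mathcal N(\tilde m)\|_{\mathscr Y}\le Ct_0^{-1/40}\|m-\tilde m\|_{\mathscr X}
\]
on the unit ball of $\mathscr X$. For large $s_0$, the map $\mathcal T\mathcal N$ is a contraction of this ball. Its fixed point $m$ is real for real $s$.

For real $t\ge t_0$ put $h=t^{-1}\p_x\mathsf m$. By \eqref{emb},
\begin{equation}\label{hg}
th=g\,\big(1+O(t^{-1/40})\big),
\end{equation}
so $h>0$ if $t_0$ is large. The conditions defining $X$ give \eqref{bc} at $x=1$, and $\mathsf m=h_x=0$ at $x=0$. Equation \eqref{meq} then gives $h_{xxx}=0$ at $x=0$. So the even extension of $h$ is continuous in $t$ with values in $C^3(\overline I)$, and it solves \eqref{eq}--\eqref{bc}. The equation is uniformly parabolic on bounded time intervals, so $h$ is smooth for $t\ge T=t_0+1$.

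Finally, let $x_*=a+b$. The asymptotic formula follows from \eqref{hg} and \eqref{gapp}. Replacing $U(\zeta)$ by $U(x)$ costs a relative error $O(t^{-1}\log t)$, and the two expressions agree up to $O(t^{-1/4})$ where $y$ is comparable to $1/t$. \qed

\section{Proof of Theorem \ref{t:rate}}

From now on $h$ is a dissipative solution, and constants may depend on it. For a.e.\ $t$, the function $W=W[h(t)]$ is in $H^1(I)$, vanishes where $h$ does, and has derivative $hh_{xxx}\mathbf 1_{h>0}$; see the appendix. We first work at such a time.

\begin{lemm}\label{l:static}
For a.e.\ $t$,
\begin{equation}\label{static}
\min h\le CD^2,\quad h(\pm a)\le CD,\quad M\le CD^{1/3},\quad \cE-PM\le C\big(D+D^{2/5}M^{4/5}\big).
\end{equation}
If moreover $\cE\le\frac12$, then $W(\pm a)\ge-CD\,\cE^{1/10}$.
\end{lemm}

\begin{proof}
We use $D$ only as an upper bound for the dissipation, so we may assume $D>0$.

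{\bf Step 1.} We claim that
\begin{equation}\label{Wlow}
W\ge-C(Dh^2)^{2/5}
\end{equation}
wherever $h\le1$, and everywhere if $\pm h_x(\pm1)\ge0$. Let $W(x_0)=-w<0$ and $h_0=h(x_0)$. By reflection, assume $h_x(x_0)\le0$. Let $[x_0,x_1]$ be the maximal interval on which $W\le-w/2$. On it $v=\sqrt h$ is positive and decreasing, and $v''\le-w/(4h_0^{3/2})$. Hence $x_1-x_0\le h_0\sqrt{8/w}$. Either hypothesis excludes $x_1=1$, except when $x_0=1$, which we will not need. So
\[
w/2=W(x_1)-W(x_0)\le\big(Dh_0(x_1-x_0)\big)^{1/2}\le CD^{1/2}h_0w^{-1/4},
\]
and \eqref{Wlow} holds in $I$.

We have $h(\pm a)\le\sqrt{2\cE}$. So the last assertion of the lemma follows from \eqref{Wlow} and $h(\pm a)\le CD$. Since $\cE$ is bounded, it remains to prove \eqref{static} for small $D$.

{\bf Step 2.} Let $\kappa=(P-2)/2$, and let $[x_1,1]\subset\overline I$ be maximal with $D\int_{x_1}^1h^{-1}\le\kappa^2$. On this interval $h>0$ and $|h_{xx}-P|\le\kappa$, so $h_{xx}>2$. As $h(0)\ge0$, we must have $x_1>-1$, and so $D\int_{x_1}^1h^{-1}=\kappa^2$.

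Let $x_+$ minimize $h$ on $[x_1,1]$. There $h\ge h(x_+)+(x-x_+)^2$, which gives $\kappa^2\le\pi Dh(x_+)^{-1/2}$. Together with \eqref{Wlow}, this shows
\[
h(x_+)\le CD^2,\qquad0\le h_x(x_+)\le CD .
\]
For $x>x_+$ we have $|h_{xx}-P|^2\le D/(x-x_+)$. Integrating, and using $h(1)=1$, we get
\begin{equation}\label{outer}
|h_x-P(x-x_+)|\le C\sqrt D\ \text{ on }[x_+,1],\qquad|x_+-a|\le C\sqrt D .
\end{equation}
Define $x_-$ near $-a$ in the same way.

{\bf Step 3.} Now \eqref{Wlow} holds throughout $I$. It says that $v''\ge-CD^{2/5}v^{-7/5}$ where $v>0$. By the maximum principle on $[x_-,x_+]$,
\[
v\le KD^{1/6}(x_+-x+D)^{5/6}
\]
for a large constant $K$, and similarly at $x_-$. With \eqref{outer}, this gives $h(\pm a)\le CD$, $M\le CD^{1/3}$ and $\int_{x_-}^{x_+}h\le M+CD^{3/2}$. Finally,
\[
\frac32\int_{x_-}^{x_+}h_x^2=\big[hh_x\big]_{x_-}^{x_+}-\int_{x_-}^{x_+}W\le CD+CD^{2/5}M^{4/5}.
\]
This and \eqref{outer} give the last bound in \eqref{static}.
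\end{proof}

Let $e(t)=\sup_{t'\ge t}\cE(h(t'))$. By \eqref{energy}, $e=\cE$ almost everywhere and $\int_t^\infty D\le e(t)$. By \eqref{static}, $e(t)\to0$. The next lemma shows that the necks impose a zero contact angle on the film, in a time averaged sense.

\begin{lemm}\label{l:bdry}
For large $t$ and $|x|\le a$,
\begin{equation}\label{bdry}
\int_t^\infty h^2(x,t')\,dt'\le Ce(t)\big(y+e(t)^{1/10}\big)^3 .
\end{equation}
\end{lemm}

\begin{proof}
Write $e=e(t)$, which we may assume positive, and $\delta=e^{1/10}$. For $t_2>t$ let $\sigma=\int_t^{t_2}h^2\,dt'$ and $\overline W=\int_t^{t_2}W\,dt'$. Lemma \ref{l:static} gives $\overline W(\pm a)\ge-Ce\delta$ and $\sigma(\pm a)\le Ce^{3/2}\le Ce\delta^3$. The equation gives $\overline W''=h(t)-h(t_2)\le h(t)$. The Green function of $(-a,a)$ is at most $y$, and $PM\le e$. Hence $\overline W\ge-Ce(y+\delta)$.

On the other hand, Cauchy--Schwarz in time gives, where $\sigma>0$,
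\[
\overline W=\frac12\sigma''-\frac32\int_t^{t_2}h_x^2\,dt'\le\frac12\sigma''-\frac38\frac{\sigma'^2}\sigma=2\sigma^{3/4}(\sigma^{1/4})'' .
\]
So $u=\sigma^{1/4}$ satisfies $u''\ge-Ce(a\mp x+\delta)u^{-3}$. For large $K$, the difference $u-Ke^{1/4}(a\mp x+\delta)^{3/4}$ is negative at both endpoints and convex where it is positive. It is therefore nonpositive. Let $t_2\to\infty$.
\end{proof}

By \eqref{static}, $\cE\le C(M+\sqrt D)$. So \eqref{bdry} gives
\[
t\,e(2t)^2\le\int_t^{2t}\cE^2\,dt'\le Ce(t)
\]
for large $t$. Thus $k(t)=te(t)$ satisfies $k(2t)^2\le Ck(t)$, and it is bounded. The second bound of Theorem \ref{t:rate} follows from $\sqrt{\min h}\le CD$. \qed

\section{A limit problem}

\subsection{Relative entropy}
By a \emph{rescaled solution} we mean a function $u=\alpha h(x_0+\beta x,t_0+\alpha\beta^4t)$ with $\alpha,\beta>0$. It solves \eqref{eq} on its domain. Put
\[
\Phi(r)=r\log r-r+1\ge0,\qquad\Psi(r)=\tfrac14\Phi(r^2),\qquad\text{so that }\Psi'(r)=r\log r .
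\]
For the moment let $U(x)$ be any smooth positive function, $F=UU'''$ and $r=u/U$. For $\phi\in C_c^\infty$ we claim that
\begin{equation}\label{ent}
\begin{aligned}
\frac d{dt}\int\phi U(r\log r-r)&+\int\phi\,q(r)+\frac12\int\phi F'(r^2-1)\\
={}&-\int\Psi(r)\,\mathcal L\phi+\frac32\int\phi''U^2(1+\log r)r_x^2\\
&+\int\phi'\Big(\frac{U^2r_x^3}{2r}-U^2r_xr_{xx}-\frac76UU'r_x^2\Big),
\end{aligned}
\end{equation}
where $\mathcal L\phi=U^2\phi''''+3UU'\phi'''+3UU''\phi''$. If $u$ is smooth and positive, the time derivative equals $\int\phi Ur_x(Ur)_{xxx}+\int\phi'uu_{xxx}\log r$. We insert \eqref{alg} and
\[
uu_{xxx}\log r-\tfrac12F(r^2-1)=U(U\Psi)_{xxx}+F\Psi-\tfrac32\big(U^2(1+\log r)r_x^2\big)_x+\frac{U^2r_x^3}{2r},
\]
and integrate by parts. The appendix extends \eqref{ent} to all rescaled solutions, along with the standard identity
\begin{equation}\label{bernis}
\int\varphi\frac{r_x^4}{r^2}=3\int\varphi\frac{r_x^2r_{xx}}r+\int\varphi'\frac{r_x^3}r,\qquad\varphi\in C_c^\infty .
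\end{equation}
The case $U=1$ gives a local entropy estimate of the type introduced in \cite{Bernis}.

\begin{lemm}\label{l:int}
Let $u$ be a rescaled solution on $[-2,2]\times[0,3]$ with $\int_{-2}^2u\,dx\le1$ for all $t$. Then
\[
\int_1^2\!\!\int_{-1}^1\big(u_{xx}^2+u_x^2+u^6\big)\le C,
\]
with an absolute constant $C$.
\end{lemm}

\begin{proof}
Take $U=1$ and $\phi=\chi^4$, where $\chi$ is a cutoff varying on a scale $\delta\le1$. Let $Z=|u_{xx}|+u_x^2/u$. The integrands on the right of \eqref{ent} are bounded by a constant times
\[
\delta^{-1}\chi^3Z^{3/2}u^{1/2}+\delta^{-2}\chi^2Zu(1+|\log u|)+\delta^{-4}\Psi(u).
\]
So \eqref{bernis} and Young's inequality give
\begin{equation}\label{locent}
\frac d{dt}\int\chi^4(u\log u-u)+\frac12\int\chi^4u_{xx}^2\le C\delta^{-4}\int_{\operatorname{supp}\chi}(1+u^3).
\end{equation}
The Gagliardo--Nirenberg inequality and the mass bound give $\|u\|_\infty\le C(1+\|u_{xx}\|_2)^{2/5}$ on intervals of length at least $2$. For $0\le\varrho\le1$, let $f(\varrho)$ be the integral of $u_{xx}^2$ over $|x|<1+\varrho$, $1-\varrho<t<2+\varrho$. Using a cutoff in time, we get
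\[
f(\varrho)\le C\delta^{-4}\big(1+f(\varrho+\delta)\big)^{2/5}.
\]
Since $f(1)<\infty$, iteration with $\delta=2^{-k}$ gives $f(0)\le C$. The other two terms follow by interpolation, using $\int u^6\le\|u\|_\infty^5$.
\end{proof}

\subsection{The limit set}
From now on $U$ is the film profile. Write $f_\kappa(x,t)=\kappa f(x,\kappa t)$. By Theorem \ref{t:rate} and \eqref{bdry}, when $\kappa t$ is large,
\begin{equation}\label{unif}
\int_{-a}^ah_\kappa(t)\,dx\le\frac Ct,\qquad\int_t^\infty h_\kappa^2\,dt'\le\frac Ct\big(y+(\kappa t)^{-1/10}\big)^3 .
\end{equation}
By Lemma \ref{l:int}, $h_\kappa$ is bounded in $L^2_tH^2_x\cap L^6$ locally in $(-a,a)\times(0,\infty)$. By the equation and the Aubin--Lions lemma, it is locally precompact in $L^2_tH^1_x\cap L^5$. By \eqref{unif}, it is also precompact as $\kappa\to\infty$ in $L^2_{\rm loc}((0,\infty);L^2(-a,a))$.

Let $\Omega$ be the set of its limit points in this last space. It is compact and invariant under $u\mapsto u_\kappa$. For $u\in\Omega$ and $r=u/U$, \eqref{unif} gives
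\begin{equation}\label{r2}
\int_t^\infty r^2(x,t')\,dt'\le C/t\quad\text{for a.e. }x .
\end{equation}

\begin{prop}[\bf Entropy inequality]\label{p:ent}
For every $u\in\Omega$ and every constant $\lambda>0$, in distributions on $(0,\infty)$,
\begin{equation}\label{entineq}
\frac d{dt}\av{r\log(r/\lambda)-r}+Q(r)+\frac12\av{r^2}\le\frac{\lambda^2}2 .
\end{equation}
\end{prop}

\begin{proof}
By the invariance of $\Omega$ we may take $\lambda=1$. Apply \eqref{ent} to $h_\kappa$ with $\phi=\phi_\eps\chi^4$. Here $\phi_\eps=(a^2-x^2)^\eps$, and $\chi$ is a cutoff equal to $0$ for $y\le\delta$ and to $1$ for $y\ge2\delta$. The function $\phi_\eps$ is concave, and $|\phi_\eps^{(k)}|\le C\eps\phi_\eps y^{-k}$ for $1\le k\le4$. By \eqref{Uas},
\[
\mathcal L\phi_\eps=\frac{\eps\phi_\eps}y\Big(\frac34A^2+O(\eps)+O(y^{1/4})\Big).
\]
This is positive for $y<y_0$ and small $\eps$, with $y_0$ fixed. Put
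\[
Z=y^{3/2}\big(|r_{xx}|+r_x^2/r\big),\qquad\Theta=\frac1\delta\int_{\delta<y<2\delta}(1+r^2\log^2r)\,dx .
\]
Since $N\ge cy$, we have $q(r)\ge c(y^3r_{xx}^2+yr_x^2)$. So \eqref{bernis} with $\varphi=\phi U^2$ gives
\[
\int\phi\,(Z^2+yr_x^2)\le C\int\phi\,q(r)+C\delta^\eps\Theta .
\]

Consider the terms on the right of \eqref{ent} in which no derivative falls on $\chi$. The first is at most $C\eps\int_{y>y_0}\Psi$. The third is at most $C\eps\int\phi(Z^2+yr_x^2)$. In the second we use $\phi_\eps''\le0$ and $-\log r\le1/r$. It is then at most
\[
C\eps\int\phi\,y^{-1/2}Z\le C\sqrt\eps\int\phi Z^2+C\eps^{3/2}\int\frac{\phi_\eps}y\le C\sqrt\eps\int\phi Z^2+C\sqrt\eps .
\]
The remaining terms are supported in $\delta<y<2\delta$. Their integrands are at most
\[
C\phi_\eps\Big(\chi^3Z^{3/2}(r^2/y)^{1/4}+\chi^2Z(1+|\log r|)(r^2/y)^{1/2}+\Psi/y\Big),
\]
so they contribute at most $\sqrt\eps\int\phi Z^2+C_\eps\delta^\eps\Theta$. Altogether,
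\begin{multline*}
\frac d{dt}\int\phi U(r\log r-r)+(1-C\sqrt\eps)\int\phi Nr_x^2+\frac12\int\phi U(r^2-1)\\
\le C\sqrt\eps+C\eps\int_{y>y_0}\Psi+C_\eps\delta^\eps\Theta .
\end{multline*}
For fixed $\eps$ and $\delta$, this passes to the limit $u\in\Omega$.

Fix a compact time interval. Cover the strip $\delta<y<2\delta$ by $O(\delta^{-5})$ rectangles of size $c\delta\times c\delta^5$. By Lemma \ref{l:int}, rescaled, the integral of $u^6$ over each is bounded. So the average of $r^6$ over the strip is $O(\delta^{-15})$. The average of $r^2$ is bounded, by \eqref{r2}. Splitting at $r=\delta^{-5}$ gives $\int\Theta\,dt\le C\log^2\delta$. We let $\delta\to0$, then $\eps\to0$, and divide by $2J$.
\end{proof}

\begin{prop}[\bf Rigidity]\label{p:rig}
Let $u\in\Omega$ and $m=\av r$. Then $m$ has a continuous nonincreasing representative.
\begin{enumerate}
\item[(a)] If $u\ne0$, then $\liminf_{t\to\infty}tm(t)>0$.
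\item[(b)] If $\liminf_{t\to0}tm(t)>0$, then $u=U/t$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal S=\av{r\log r}$. Using \eqref{entineq} for two values of $\lambda$, we see that $\mathcal S$ and $m$ have locally bounded variation. The singular part of the measure $d\mathcal S-(1+\log\lambda)\,dm$ is nonpositive for every $\lambda$. So $m$ is locally absolutely continuous, and the singular part of $d\mathcal S$ is nonpositive. Letting $\lambda\to0$ shows that $m'\le0$.

On the interval where $m>0$, define
\[
p=-\frac{m'}{m^2},\qquad V=\frac{\Var r}{m^2},\qquad\cH=\Big\langle\frac rm\log\frac rm\Big\rangle=\frac{\mathcal S}m-\log m .
\]
By Jensen's inequality, $0\le\cH\le\log(1+V)$. At almost every time, the absolutely continuous part of \eqref{entineq} holds for all $\lambda$ at once. The choice $\lambda^2=pm^2$ (or $\lambda\to0$, if $p=0$) gives
\[
d\cH\le\Big(p\cH-\frac12(p\log p-p)-\frac12(1+V)-\frac{Q(r)}{m^2}\Big)m\,dt .
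\]
By \eqref{nash},
\[
\frac12(1+V)+\frac{Q(r)}{m^2}\ge\frac12(1+V)^2+\frac V{126}\ge\frac12e^{2\cH}+\frac\cH{126}.
\]
In the time variable $d\sigma=m\,dt$ we conclude that
\begin{equation}\label{lyap}
d\cH\le-\Big(\frac\cH{126}+\frac12e^{2\cH}\,\Phi\big(pe^{-2\cH}\big)\Big)d\sigma,\qquad\frac{d\log m}{d\sigma}=-p .
\end{equation}

(a) Start at a time when $m>0$. By \eqref{lyap}, $\cH$ and $\int\Phi(pe^{-2\cH})\,d\sigma$ stay bounded afterwards. So $\int p\,d\sigma\le C$ on every $\sigma$-interval of length at most one, and $m$ decreases there by at most a fixed factor. Hence $m$ never vanishes and $\sigma\to\infty$. The unit $\sigma$-interval that ends at time $t$ has duration at least $c/m(t)$. Thus $tm(t)\ge c$ for large $t$.

(b) By \eqref{r2}, $V$, and hence $\cH$, is bounded along a sequence of times tending to $0$. Moreover $\sigma\to-\infty$ as $t\to0$. So \eqref{lyap} forces $\cH=0$, and then $p=1$. This means $r=m(t)=1/(t+t_0)$, and the hypothesis gives $t_0=0$.
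\end{proof}

\section{Proof of Theorem \ref{t:univ}}

{\bf Step 1.} (Either $\Omega=\{0\}$ or $\Omega=\{U/t\}$.) Suppose that $\Omega$ contains some $u\ne0$. By Proposition \ref{p:rig}(a), a limit point of $u_\kappa$ as $\kappa\to\infty$ satisfies $tm\ge c$ for all $t$. By part (b) it equals $U/t$. So $h_{\kappa_n}\to U/t$ for some $\kappa_n\to\infty$.

The function $\alpha(\kappa)=\int_1^2\!\int_{-a}^ah_\kappa$ is continuous, and $\alpha(\kappa_n)\to2J\log2$. We claim that $\alpha>J\log2$ for all large $\kappa$. If not, let $\kappa_n'$ be the first value after $\kappa_n$ at which $\alpha=J\log2$. Then $\kappa_n'/\kappa_n\to\infty$, because $U/t$ is scale invariant. A limit point $u$ of $h_{\kappa_n'}$ therefore satisfies $\int_t^{2t}\!\int u\ge J\log2$ for $t\le1$, with equality at $t=1$. By Proposition \ref{p:rig}(b), $u=U/t$, which contradicts the equality. This proves the claim. Hence Proposition \ref{p:rig}(b) applies to every element of $\Omega$.

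By \eqref{static}, Theorem \ref{t:rate} and H\"older's inequality, $\int_t^{2t}(\cE-PM)\,dt'=O(t^{-3/5})$. So $\kappa e(\kappa t)$ converges in $L^1_{\rm loc}(0,\infty)$, to $0$ in the first case and to $2PJ/t$ in the second. Since $e$ is monotone,
\begin{equation}\label{elim}
te(t)\to0\ \text{ if }\Omega=\{0\},\qquad te(t)\to2PJ\ \text{ if }\Omega=\{U/t\}.
\end{equation}

{\bf Step 2.} (The case $\Omega=\{U/t\}$.) For a rescaled solution $u$ and $\phi\in C_c^\infty$,
\begin{equation}\label{mom}
\frac d{dt}\int\phi u=\int\Big(\frac32\phi''u_x^2-\frac12\phi''''u^2\Big).
\end{equation}
For $u=h_\kappa$ and $\phi$ supported in $(-a,a)$, the right side converges in $L^1_{\rm loc}(0,\infty)$. Hence $h_\kappa(1)\to U$ in distributions. The right side of \eqref{locent} is bounded in $L^2_{\rm loc}(0,\infty)$. Integrating \eqref{locent} from times just below $1$, we get
\[
\limsup_{\kappa\to\infty}\int\chi^4(h_\kappa\log h_\kappa-h_\kappa)\Big|_{t=1}\le\int\chi^4(U\log U-U).
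\]
These two facts give $\int\chi^4U\,\Phi(h_\kappa(1)/U)\to0$. So $th(t)\to U$ in $L^1_{\rm loc}(-a,a)$. By \eqref{elim}, $\limsup tM\le2J=\int U$, so the convergence holds in $L^1(-a,a)$. Since $PM\le\cE\le e$, we also get $t\cE\to2PJ$. This is (i).

{\bf Step 3.} (The case $\Omega=\{0\}$.) By \eqref{elim}, $t\cE\to0$ and $tM\to0$. We use an iteration of Stampacchia type. Fix $0<a'<a$ and set
\[
a_k=a'+2^{-k}(a-a'),\qquad G_k=\sup_{t\ge T}\ t\int_{|x|<a_k}h(t)\,dx .
\]
Then $G_0\to0$ as $T\to\infty$. Let $\phi$ be a cutoff equal to $1$ on $|x|\le a_{k+1}$ and supported in $|x|\le\frac12(a_k+a_{k+1})$.

Assume that $0<G_k^{1/5}\le c2^{-k}$. For $t\ge T$ and $0<\sigma\le t$, put $m=G_k/t$ and $\delta=(m\sigma)^{1/5}\le G_k^{1/5}$. Lemma \ref{l:int} applies to the function $(x,t')\mapsto\frac\delta mh(x_0+\delta x,t+\sigma t')$ for every $x_0\in\operatorname{supp}\phi$. Summing over $O(1/\delta)$ points $x_0$ gives
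\[
\int_{t+\sigma}^{t+2\sigma}\!\!\int_{\operatorname{supp}\phi}(h_x^2+h^2)\le Cm(m\sigma)^{1/5}.
\]
We sum over $\sigma=2^{-j}t$, $j\ge1$, and find that the integral over $[t,2t]$ is at most $CG_k^{6/5}/t$. Summing dyadically, the same bound holds over $[t,\infty)$. Now integrate \eqref{mom} from $t$ to $\infty$. We obtain
\[
G_{k+1}\le C\,16^kG_k^{6/5}.
\]
If $T$ is large, induction gives $G_k\le2^{-20k}G_0$ for all $k$. So $h=0$ on $[-a',a']\times[T,\infty)$. This is (ii). \qed

\appendix
\section{Weak solutions}

\emph{Existence.} The solutions of \cite[Theorem A.1]{CENV} are limits of solutions $h^n$ with mobility $\sqrt{(h^n)^2+n^{-2}}$, which satisfy the energy identity. By a diagonal argument, the convergence is uniform and holds in $L^2_tH^1$ on every bounded time interval. Along a subsequence, $E(h^n(t_1))\to E(h(t_1))$ for a.e.\ $t_1$. On compact subsets of $\{h>0\}$, $h^n_{xxx}$ converges weakly in $L^2$. Lower semicontinuity gives \eqref{energy}, so these solutions are dissipative.

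\emph{The flux.} Let $h(t)\in H^2$ and $D(h(t))<\infty$. On each component of $\{h(t)>0\}$ we have $W'=hh_{xxx}\in L^2$, so $W$ has limits at the endpoints. At a zero $x_0$ of $h$ we have $h_x=0$. A nonzero limit of $W$ there would give $|h_{xx}|\ge c/|x-x_0|$, which is not in $L^2$. Hence $W\in H^1(I)$ and $W'=hh_{xxx}\mathbf 1_{h>0}$. In particular $h_t\in L^2_tH^{-1}$.

\emph{The entropy identity.} Let $u$ be a rescaled solution, $u^\eps=u+\eps$ and $r^\eps=u^\eps/U$. Identity \eqref{bernis} holds for $r^\eps$. It implies that $u_x^2/u$, taken to be zero on $\{u=0\}$, is locally in $L^2_{t,x}$. Since $W[u]=W[u^\eps]-\eps u_{xx}$, the chain rule gives
\[
\frac d{dt}\int\phi U(r^\eps\log r^\eps-r^\eps)=-\int W[u^\eps](\phi\log r^\eps)_{xx}+\eps\int u_{xx}(\phi\log r^\eps)_{xx}.
\]
The spatial integrations by parts leading to \eqref{ent} apply to the first term on the right, by density among positive $H^2$ functions. The second term tends to zero in $L^1_{\rm loc}(dt)$, because
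\[
\eps\,|(\phi\log r^\eps)_{xx}|\le C\eps|\log\eps|+\frac{C\eps}{u+\eps}\Big(|u_x|+|u_{xx}|+\frac{u_x^2}u\Big)
\]
and $u_x=u_{xx}=0$ a.e.\ on $\{u=0\}$. Dominated convergence now gives \eqref{ent} and \eqref{bernis} for $u$.

\end{document}
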